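\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Dd}{\mathcal{D}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\mm}{\mathbf{m}}

\title{Hirzebruch's inequality in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the inequalities of Hirzebruch and Langer for $n$ points in the projective plane hold over every field of characteristic $p$, up to an error of order $n^4/p^2$ and with no lifting hypothesis. In particular they hold asymptotically when $n=o(p)$ and exactly when $n\le\sqrt p$. We also obtain the weighted version in every dimension, and we extend Kelly's solution of Serre's Sylvester--Gallai problem to sets of at most $p^{2/3}$ points. The proofs consist in restricting a logarithmic bundle to a line.
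\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Given a set $P$ of $n$ points in the projective plane, let $t_k$, for $k\ge2$, be the number of lines containing exactly $k$ points of $P$. Counting pairs gives
\begin{equation}\label{pairs}
\sum_k k(k-1)t_k=n(n-1).
\end{equation}
Over $\CC$ there are much deeper restrictions. Hirzebruch \cite{Hir} applied the Miyaoka--Yau inequality to covers branched along the dual line arrangement, and proved that
\begin{equation}\label{hir}
t_2+t_3\ \ge\ n+\sum_{k\ge5}(k-4)t_k
\end{equation}
whenever no line contains $n-1$ points of $P$. Later on, Langer \cite{La1} used an orbifold Miyaoka--Yau inequality to show that, if no line contains more than $2n/3$ points of $P$, then
\begin{equation}\label{lan}
\sum_k k\,t_k\ \ge\ \frac{n(n+3)}3 .
\end{equation}
Under this hypothesis (\ref{lan}) implies (\ref{hir}). Among the consequences are Kelly's answer \cite{Ke} to a problem of Serre, namely that complex Sylvester--Gallai configurations are planar, and the lower bound $n^2/12$ for the number of lines determined by a set as in (\ref{lan}); see \cite{dZ}. De Borbon and Panov \cite{dBP} extended (\ref{lan}) to weighted arrangements in any dimension by means of parabolic bundles. Recently Kroeker and Lund \cite{KL} gave an elementary proof of the resulting incidence inequality, based on putting the points in nearly isotropic position for a Hermitian form.

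It is natural to ask what remains of these inequalities in characteristic $p$. They cannot survive unconditionally: (\ref{lan}) fails for every set of more than $3p$ points of $\PP^2(\FF_p)$; see Example \ref{fail}. The problem is therefore whether they hold for sets which are small compared with $p$. As far as we know, two kinds of answers were available. Langer \cite{La2} proved logarithmic Bogomolov--Miyaoka--Yau inequalities for surfaces which lift modulo $p^2$, but a configuration with many collinearities need not lift. Transfer principles to characteristic zero, such as that of Grosu \cite{Gr}, need no lifting hypothesis, but they require $n$ to be of iterated logarithmic size in $p$. On the other hand, Lewko \cite{Le} and Miao and Xie \cite{MX} have recently established the Szemer\'edi--Trotter theorem in positive characteristic. For small sets with few collinear points this gives the order of magnitude of the left side of (\ref{lan}), but not the constant $1/3$, on which the applications above depend.

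The goal of the present paper is to recover this constant, with an explicit error term.

\begin{theorem*}
Let $P$ be a set of $n$ points in the projective plane over a field of characteristic $p$, with at most $2n/3$ of them on any line. Then
\[
\sum_k k\,t_k\ \ge\ \frac{n(n+3)}3-\frac{n^4}{p^2}.
\]
If $n\le\sqrt p$, then the inequality {\rm(\ref{lan})} holds with no error term.
\end{theorem*}

This settles the asymptotic form of the problem. Indeed, the lower bound $(1/3-\varepsilon)n^2$ holds for $n\le\sqrt\varepsilon\,p$, and no range of larger order in $p$ is possible. We do not obtain the \emph{exact} inequality in a range linear in $p$, and we leave this as Question \ref{linear}.

The paper is organized as follows.

In Section \ref{prelim} we attach to a weighted set of points the logarithmic bundle of the dual multiarrangement, in the sense of Ziegler \cite{Zi}, and we study its restriction to a line. The central result is Lemma \ref{key}: as long as the total weight is less than $2p$, the splitting type is balanced up to an error which does not depend on the weights. It extends to arbitrary rank a bound of Abe \cite{Abe} for multiarrangements of rank two.

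In Section \ref{weighted} we compare this splitting type with the local structure of the bundle at the multiple points. The main terms grow quadratically with the weights while the error stays fixed, and we obtain the inequality of de Borbon and Panov with an error term (Theorem \ref{main}).

In Section \ref{plane} we specialize to the plane. Besides the theorem above (Theorem \ref{langerp}), we prove that:
\begin{itemize}
\item Hirzebruch's inequality (\ref{hir}) holds with an error of at most $3n^4/(4p^2)$, hence exactly for $n\le\sqrt p$; see Theorem \ref{hirp};
\item a set with at most $2n/3$ collinear points determines at least $n^2/12-n^4/(2p^2)$ lines; see Corollary \ref{beck}.
\end{itemize}

Finally, in Section \ref{sg} we deal with Serre's problem. We prove in Theorem \ref{kelly} that a Sylvester--Gallai configuration of $n$ points in characteristic $p$
\begin{itemize}
\item is contained in a plane if $n\le p^{2/3}$, and
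\item is contained in a space of dimension three if $n<2p/5$.
\end{itemize}

\section{Preliminaries}\label{prelim}

We work over a field $K$ of characteristic $p>0$. All the arguments remain valid in characteristic zero with the convention $p=\infty$. Linear dependence is unaffected by field extensions, so we assume that $K$ is algebraically closed.

Let $V$ be a vector space of dimension $r\ge3$, and let $P=\{z_1,\dots,z_n\}$ be a nonempty set of points in the space $\PP^{r-1}$ of one-dimensional subspaces of $V^*$. We represent $z_i$ by a linear form $\alpha_i$ on $V$. A \emph{connecting line} is a line containing at least two points of $P$, and $t_k$ is the number of those containing exactly $k$. A \emph{weight} on $P$ is a sequence $\mm=(m_1,\dots,m_n)$ of positive integers. We set $|\mm|=\sum_i m_i$ and, for a linear subspace $\Lambda\subset\PP^{r-1}$, we set $\mm(\Lambda)=\sum_{z_i\in\Lambda}m_i$.

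\begin{definition}
The weight $\mm$ is \emph{semistable} if
\[
\mm(\Lambda)\le\frac{\dim\Lambda+1}{r}\,|\mm|
\]
for every linear subspace $\Lambda\subset\PP^{r-1}$. The set $P$ is \emph{semistable} if the constant weights are.
\end{definition}

If some weight is semistable, then the forms $\alpha_i$ span $V^*$, and so $n\ge r$. For $r=3$, the set $P$ is semistable if and only if no line contains more than $2n/3$ of its points.

\subsection{The logarithmic bundle of a weighted set}\label{setup}

Choose a general subspace $T\subset V$ of dimension three, so that any independent set of at most three forms $\alpha_i$ remains independent on $T$. The restrictions $\ell_i=\alpha_i|_T$ define $n$ distinct lines in the plane $\PP^2$ of one-dimensional subspaces of $T$. Three of these lines are concurrent if and only if the corresponding points of $P$ are collinear. Thus the multiple points of this arrangement correspond to the connecting lines $L$ of $P$, and we denote them by $x_L$.

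Choose coordinates $x,y,z$ on $T$ such that the line $H=\{z=0\}$ does not belong to the arrangement and contains no point $x_L$, and such that $[1:0:0]$ lies on no line of the arrangement. After rescaling the forms $\alpha_i$, we have
\[
\ell_i(x,y,0)=x-s_iy
\]
with pairwise distinct $s_1,\dots,s_n\in K$. Put $S=K[x,y,z]$ and consider the graded module
\[
D(\mm)=\{\theta\in V\otimes S \mid \alpha_i(\theta)\in\ell_i^{m_i}S \text{ for all } i\}.
\]
For $r=3$ this is the module of logarithmic derivations of a multiarrangement, introduced in \cite{Zi}. The associated sheaf $\Dd$ fits into an exact sequence
\begin{equation}\label{seq}
0\longrightarrow\Dd\longrightarrow V\otimes\Oo_{\PP^2}\xrightarrow{\ (\alpha_i)\ }\bigoplus_{i=1}^n\Oo_{\PP^2}/(\ell_i^{m_i})\longrightarrow\Cc\longrightarrow0,
\end{equation}
and $D(\mm)_k=\mathrm H^0(\Dd(k))$. The middle map is surjective at every point lying on at most one of the lines, so $\Cc$ is supported at the points $x_L$.

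The same conditions define on $H$ the module
\[
M(\mm)=\{f\in V\otimes K[s] \mid (s-s_i)^{m_i}\text{ divides }\alpha_i(f) \text{ for all } i\}.
\]
Here we also allow some $m_i$ to be zero. The elements of degree at most $k$ form a space $M(\mm)_{\le k}$. It is the space of sections of the $k$-th twist of the kernel of the surjection
\[
V\otimes\Oo_H\longrightarrow\bigoplus_{i=1}^n K[s]/(s-s_i)^{m_i}.
\]
By Grothendieck's theorem this kernel is isomorphic to $\bigoplus_{j=1}^r\Oo_H(-a_j)$, with
\begin{equation}\label{sum}
0\le a_1\le\dots\le a_r,\qquad a_1+\dots+a_r=|\mm|.
\end{equation}
We call $(a_1,\dots,a_r)$ the \emph{splitting type} of $\mm$. In concrete terms, there is a basis $f_1,\dots,f_r$ of $M(\mm)$, with $\deg f_j\le a_j$, such that
\begin{equation}\label{basis}
M(\mm)_{\le k}=\bigoplus_{j=1}^r K[s]_{\le k-a_j}\,f_j\qquad\text{for all }k.
\end{equation}
In particular, the span of $M(\mm)_{\le k}$ over $K(s)$ has dimension $\#\{j\mid a_j\le k\}$.

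\subsection{The splitting lemma}

The next result is the only place where the characteristic intervenes. Its proof is a Wronskian argument: differentiation lowers all the weights by one, and semistability forces it to produce new directions. The analogous statement in rank two and characteristic zero is due to Abe \cite{Abe}.

\begin{lemma}\label{key}
Let $\mm$ be a semistable weight with $|\mm|<2p$. Then its splitting type satisfies
\[
a_r-a_1\le n-r.
\]
\end{lemma}

\begin{proof}
Put $\mm'=(m_1-1,\dots,m_n-1)$, and let $(a'_1,\dots,a'_r)$ be its splitting type. We claim that
\begin{equation}\label{interlace}
a'_{j+1}\le a_j-1\qquad\text{for }1\le j\le r-1.
\end{equation}

Fix $j$ and set $a=a_j$. A constant element of $M(\mm)$ is killed by all the forms $\alpha_i$, hence it is zero, and so $a\ge1$. Moreover, $a\le a_{r-1}\le|\mm|/2<p$. Let $N$ and $N'$ be the $K(s)$-spans of $M(\mm)_{\le a}$ and $M(\mm')_{\le a-1}$, respectively. For $f\in M(\mm)_{\le a}$, both
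\[
\frac{df}{ds}\qquad\text{and}\qquad af-s\,\frac{df}{ds}
\]
belong to $M(\mm')_{\le a-1}$. Since $a\ne0$ in $K$, the space $N'$ contains $f$ and $df/ds$. In particular $N\subset N'$.

Assume that (\ref{interlace}) fails. Then $\dim N'\le j\le\dim N$, so $N=N'$ has dimension exactly $j$. It follows that $a_j<a_{j+1}$, that $f_1,\dots,f_j$ is a basis of $N$, and, by the Leibniz rule, that $N$ is stable under $d/ds$.

Let $W=N\cap V$ be the space of constant vectors in $N$. Every polynomial vector $f\in N$ of degree $e<p$ has all its coefficients in $W$. Indeed, its $e$-th derivative is $e!$ times its leading coefficient $v$, so $v\in W$, and we may apply induction to $f-s^ev$. Thus $f_1,\dots,f_j\in W\otimes K[s]$, and consequently $\dim W=j$.

Now consider the determinant $\delta\in K[s]$ of $f_1,\dots,f_j$ with respect to a basis of $W$. It is nonzero and, because $a_j<a_{j+1}$, we have
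\[
\deg\delta\le a_1+\dots+a_j<\frac jr\,|\mm|.
\]
If $\alpha_i|_W\neq0$, then $\alpha_i$ can be taken as one of the coordinates on $W$, and so $(s-s_i)^{m_i}$ divides $\delta$. The forms $\alpha_i$ vanishing on $W$ lie in a subspace of $V^*$ of dimension $r-j$, so by semistability their total weight is at most $(r-j)|\mm|/r$. Hence $\deg\delta\ge j|\mm|/r$. This contradiction proves (\ref{interlace}).

We also have $a'_1\le a'_2\le a_1-1$. Adding this to the inequalities (\ref{interlace}) and using (\ref{sum}), we get
\[
|\mm|-n=\sum_{j=1}^r a'_j\le(a_1-1)+\sum_{j=1}^{r-1}(a_j-1)=|\mm|+a_1-a_r-r,
\]
which is the assertion.
\end{proof}

\begin{remark}\label{frob}
An upper bound on $|\mm|$ is really needed. Suppose that $r=3$, that the forms $\alpha_i$ have coefficients in $\FF_p$ for some coordinates $u_0,u_1,u_2$ on $V$, and that all the weights are equal to some $\mu\le p$. The vector $\theta=(u_0^p,u_1^p,u_2^p)$ satisfies $\alpha_i(\theta)=\alpha_i^p$, so $a_1\le p$. Since $a_3\ge|\mm|/3$, the conclusion of Lemma \ref{key} fails as soon as $|\mm|\ge3p+3n$.
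\end{remark}

\section{The weighted inequality}\label{weighted}

In this section we compute the Hilbert polynomial of $D(\mm)$ from the multiple points of the arrangement, and we bound it by restricting to $H$. The first step is a form of the local-global formula of Abe, Terao and Wakefield \cite{ATW}. The second one is the comparison between Chern classes and splitting types of Elencwajg and Forster \cite{EF}. We include the proofs, which are short and do not depend on the characteristic.

Write $q(k)=(k+1)(k+2)/2$, so that
\begin{equation}\label{taylor}
q(k-e)=q(k)-e\left(k+\tfrac32\right)+\tfrac12e^2 .
\end{equation}
For a connecting line $L$, let $c_L$ be the length of $\Cc$ at $x_L$.

\begin{lemma}\label{local}
For every connecting line $L$ we have
\[
2c_L\ \ge\ \frac12\,\mm(L)^2-\sum_{z_i\in L}m_i^2 .
\]
\end{lemma}

\begin{proof}
Let $R=K[u,v]$, where $u,v$ are affine coordinates on $\PP^2\setminus H$ centered at $x_L$. The equations $\ell_i$ with $z_i\in L$ become linear forms in $u,v$, and the other ones are units at $x_L$. The forms $\alpha_i$ with $z_i\in L$ factor through a quotient $V_L$ of $V$ of dimension two. Hence $c_L$ is the dimension of the cokernel of the graded map
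\[
\varphi:V_L\otimes R\longrightarrow\bigoplus_{z_i\in L}R/(\ell_i^{m_i}),
\]
this cokernel being supported at the origin.

The image of $\varphi$ has no nonzero submodule of finite length, so it has projective dimension at most one. Therefore $\ker\varphi\cong R(-e_1)\oplus R(-e_2)$ for some integers $e_1,e_2$. Counting dimensions in degrees at most $k$, for $k\gg0$, and using (\ref{taylor}), we find
\begin{align*}
c_L&=q(k-e_1)+q(k-e_2)-2q(k)+\sum_{z_i\in L}\bigl(q(k)-q(k-m_i)\bigr)\\
&=\bigl(\mm(L)-e_1-e_2\bigr)\left(k+\tfrac32\right)+\frac12\Bigl(e_1^2+e_2^2-\sum_{z_i\in L}m_i^2\Bigr).
\end{align*}
The left side does not depend on $k$, so $e_1+e_2=\mm(L)$. The assertion follows from $e_1^2+e_2^2\ge(e_1+e_2)^2/2$.
\end{proof}

\begin{proposition}\label{restrict}
For every weight $\mm$, with splitting type $(a_1,\dots,a_r)$, we have
\[
\sum_{i=1}^n m_i^2+2\sum_Lc_L\ \le\ \sum_{j=1}^r a_j^2 .
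\]
\end{proposition}

\begin{proof}
By (\ref{seq}), Serre vanishing and (\ref{taylor}), for $k\gg0$ we have
\begin{align*}
\dim D(\mm)_k&=r\,q(k)-\sum_i\bigl(q(k)-q(k-m_i)\bigr)+\sum_Lc_L\\
&=r\,q(k)-|\mm|\left(k+\tfrac32\right)+\frac12\sum_im_i^2+\sum_Lc_L .
\end{align*}
On the other hand, the restriction $\theta\mapsto\theta(s,1,0)$ maps $D(\mm)_k$ to $M(\mm)_{\le k}$. Since $z$ is coprime to every $\ell_i$, its kernel is $zD(\mm)_{k-1}$. Thus (\ref{basis}) and (\ref{sum}) give, for $k\ge a_r$,
\[
\dim D(\mm)_k\le\sum_{h=0}^k\dim M(\mm)_{\le h}=\sum_jq(k-a_j)=r\,q(k)-|\mm|\left(k+\tfrac32\right)+\frac12\sum_ja_j^2 .
\]
It remains to compare the two expressions.
\end{proof}

We can now prove the general inequality. Up to normalization, its left side is the quadratic form considered in \cite{dBP}.

\begin{theorem}\label{main}
Let $\mm$ be a semistable weight on a set $P$ of $n$ points in $\PP^{r-1}$, with $|\mm|<2p$. Then
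\[
\sum_{i=1}^nm_i^2+\sum_{|L\cap P|\ge3}\Bigl(\frac{\mm(L)^2}2-\sum_{z_i\in L}m_i^2\Bigr)-\frac{|\mm|^2}r\ \le\ \frac{\lfloor r^2/4\rfloor}{r}\,(n-r)^2 .
\]
\end{theorem}

\begin{proof}
Apply Lemma \ref{local} to the lines with at least three points, and the bound $c_L\ge0$ to the other ones. By Proposition \ref{restrict} and (\ref{sum}), the left side is at most
\[
\sum_ja_j^2-\frac{|\mm|^2}r=\frac1r\sum_{i<j}(a_i-a_j)^2 .
\]
By Lemma \ref{key}, all the $a_j$ lie in an interval of length $n-r$. The last sum is a convex function of $(a_1,\dots,a_r)$, so its maximum is attained when each $a_j$ is an endpoint of that interval. In that case at most $\lfloor r^2/4\rfloor$ of its terms are nonzero.
\end{proof}

\begin{remark}
In characteristic zero we may replace $\mm$ by $\mu\mm$, divide by $\mu^2$ and let $\mu\to\infty$. The left side in Theorem \ref{main} is then at most $0$, which gives an algebraic proof of the inequality of \cite{dBP} for integral weights.
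\end{remark}

\begin{corollary}\label{constant}
Let $P\subset\PP^{r-1}$ be a semistable set of $n$ points. For every positive integer $\mu$ with $\mu n<2p$, we have
\[
\sum_kk\,t_k\ \ge\ \Bigl(1-\frac2r\Bigr)n^2+n-\frac{2\lfloor r^2/4\rfloor}{r}\cdot\frac{(n-r)^2}{\mu^2}.
\]
\end{corollary}

\begin{proof}
Take all the weights equal to $\mu$. Notice that $k^2/2-k$ vanishes for $k=2$, and that (\ref{pairs}) holds in any dimension. The left side in Theorem \ref{main} is therefore
\[
\mu^2\Bigl(n+\sum_k\Bigl(\frac{k^2}2-k\Bigr)t_k-\frac{n^2}r\Bigr)=\frac{\mu^2}2\Bigl(\Bigl(1-\frac2r\Bigr)n^2+n-\sum_kk\,t_k\Bigr).\qedhere
\]
\end{proof}

\section{Sets of points in the plane}\label{plane}

Throughout this section $r=3$.

\subsection{Langer's inequality}

\begin{theorem}\label{langerp}
Let $P$ be a set of $n$ points in the plane, with at most $2n/3$ of them on any line. Then
\begin{equation}\label{lanp}
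\sum_kk\,t_k\ \ge\ \frac{n(n+3)}3-\frac{n^4}{p^2}.
\end{equation}
If $n\le\sqrt p$, then $\sum_kk\,t_k\ge n(n+3)/3$.
\end{theorem}

\begin{proof}
By Corollary \ref{constant}, for every positive integer $\mu<2p/n$ we have
\begin{equation}\label{lanmu}
\sum_kk\,t_k\ \ge\ \frac{n(n+3)}3-\frac{4(n-3)^2}{3\mu^2}.
\end{equation}
If $n\le2p/3$, take $\mu=\lceil2p/n\rceil-1$. Then $\mu\ge(2p-n)/n\ge4p/(3n)$, and the error term in (\ref{lanmu}) is at most $3n^4/(4p^2)$. If $n>2p/3$, the right side of (\ref{lanp}) is less than $n$, while the left side is at least $n$ because every point lies on a connecting line. This proves (\ref{lanp}).

Now assume that $n^2\le p$. Since $n\ge3$, we may take $\mu=2n-5$, and then the error term in (\ref{lanmu}) is strictly less than $1/3$. As $\sum_kk\,t_k-n(n+3)/3$ belongs to $\frac13\mathbb Z$, it is nonnegative.
\end{proof}

The next two examples concern the sharpness of the main term and of the range.

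\begin{example}
Let $d\ge3$ be prime to $p$, and let $P$ be dual to the $n=3d$ lines of
\[
(x^d-y^d)(y^d-z^d)(z^d-x^d)=0 .
\]
The connecting lines of $P$ are $d^2$ lines with three points, and three further lines with $d$ points. Hence $\sum_kk\,t_k=3d^2+3d=n(n+3)/3$. So the main term in Theorem \ref{langerp} is attained in every characteristic.
\end{example}

\begin{example}\label{fail}
Let $P\subset\PP^2(\FF_p)$ have $n>3p$ points. A line contains at most $p+1\le2n/3$ of them, and each point lies on at most $p+1$ connecting lines. Thus
\[
\sum_kk\,t_k\le n(p+1)=\frac{n(n+3)}3-\frac{n(n-3p)}3,
\]
and (\ref{lan}) fails. For $n=6p$ and $p\ge5$, the deficit is at least $n^4/(216p^2)$, which has the order of the error term in (\ref{lanp}). If $n/p\to\infty$, then $\sum_kk\,t_k=o(n^2)$.
\end{example}

Over $\CC$, de Zeeuw \cite{dZ} derived from Langer's inequality a lower bound for the number of connecting lines. The same deduction now applies in characteristic $p$.

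\begin{corollary}\label{beck}
A set of $n$ points in the plane, with at most $2n/3$ of them on any line, determines at least
\[
\frac{n^2}{12}-\frac{n^4}{2p^2}
\]
connecting lines.
\end{corollary}

\begin{proof}
Write $\sum_kk\,t_k=\xi n^2$. By (\ref{pairs}) we have $\sum_kk^2t_k\le(1+\xi)n^2$, so the Cauchy--Schwarz inequality gives $\sum_kt_k\ge n^2\xi^2/(1+\xi)$. The function $\xi^2/(1+\xi)$ is convex for $\xi\ge0$, so it lies above its tangent at $\xi=1/3$. By (\ref{lanp}) we get
\[
\frac{\xi^2}{1+\xi}\ge\frac1{12}+\frac7{16}\Bigl(\xi-\frac13\Bigr)\ge\frac1{12}-\frac{7n^2}{16p^2}.\qedhere
\]
\end{proof}

\subsection{Hirzebruch's inequality}

\begin{theorem}\label{hirp}
Let $P$ be a set of $n$ points in the plane, with at most $n-2$ of them on any line. Then
\[
t_2+t_3\ \ge\ n+\sum_{k\ge5}(k-4)t_k-\frac{3n^4}{4p^2}.
\]
In particular, {\rm(\ref{hir})} holds if $n\le\sqrt p$.
\end{theorem}

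\begin{proof}
The second assertion follows from the first, because both sides of (\ref{hir}) are integers. We distinguish two cases.

(a) Assume first that no line contains more than $2n/3$ points of $P$. By (\ref{pairs}) we have
\[
3\sum_kk\,t_k-n(n+3)=\sum_kk(4-k)t_k-4n .
\]
Hence (\ref{lanp}) can be rewritten as
\[
4t_2+3t_3\ \ge\ 4n+\sum_{k\ge5}k(k-4)t_k-\frac{3n^4}{p^2},
\]
and the assertion follows after dividing by $4$.

(b) Assume now that a line $L_0$ contains $h>2n/3$ points of $P$, and put $g=n-h$. Then $g\ge2$ and $h>2g\ge g+2$; in particular $h\ge5$. For a line $L$, let $j_L$ be the number of points of $P\setminus L_0$ on $L$. In the following sums $L$ runs over the lines with $j_L\ge2$, so that $\sum_Lj_L(j_L-1)=g(g-1)$.

There are $hg$ pairs formed by a point of $P\cap L_0$ and a point of $P\setminus L_0$. At most $\sum_Lj_L$ of them span a line with $j_L\ge2$, and each of the others spans a line with exactly two points. Therefore
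\[
t_2\ge hg-\sum_Lj_L,\qquad\sum_{k\ge5}(k-4)t_k\le h-4+\sum_L\max\{j_L-3,0\}.
\]
Since $j+\max\{j-3,0\}\le j(j-1)$ for $j\ge2$, we obtain
\[
t_2-\sum_{k\ge5}(k-4)t_k\ \ge\ hg-g(g-1)-h+4=n+(g-2)(h-g-2)\ \ge\ n.\qedhere
\]
\end{proof}

\begin{corollary}
Every non-collinear set of $n\le p^{2/3}$ points in the plane has a connecting line with at most three points.
\end{corollary}

\begin{proof}
If exactly $n-1$ points are collinear, then $t_2>0$. Otherwise Theorem \ref{hirp} gives $t_2+t_3\ge n/4$.
\end{proof}

\section{Sylvester--Gallai configurations}\label{sg}

Recall that a finite set of points in a projective space is a \emph{Sylvester--Gallai configuration} if $t_2=0$. Kelly \cite{Ke} proved that over $\CC$ such a set is contained in a plane; see \cite{DSW} for a different proof. In characteristic $p$ the sets $\PP^N(\FF_p)$ show that some bound on the number of points is necessary. In order to apply Corollary \ref{constant}, we first observe that semistability is automatic.

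\begin{lemma}\label{sgss}
A Sylvester--Gallai configuration $P$ which spans $\PP^{r-1}$ is semistable.
\end{lemma}

\begin{proof}
Let $\Lambda$ be a proper linear subspace and take $z\in P\setminus\Lambda$. The lines joining $z$ to the points of $P\cap\Lambda$ are distinct, and each contains a third point of $P$, which is not in $\Lambda$. So the span of $\Lambda$ and $z$ contains at least $2|P\cap\Lambda|$ points of $P$. By descending induction, a subspace of dimension $j-1$ contains at most $2^{j-r}n$ points of $P$. Finally, $2^{j-r}\le j/r$ for $1\le j\le r$.
\end{proof}

\begin{theorem}\label{kelly}
Let $P$ be a Sylvester--Gallai configuration of $n$ points over a field of characteristic $p$.
\begin{itemize}
\item[(a)] If $n\le p^{2/3}$, then the span of $P$ has dimension at most two.
\item[(b)] If $n<2p/5$, then the span of $P$ has dimension at most three.
\end{itemize}
\end{theorem}

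\begin{proof}
Set $r=4$ in case (a) and $r=5$ in case (b), and assume that the span of $P$ has dimension at least $r-1$. A general projection from this span onto $\PP^{r-1}$ is injective on $P$ and maps it to a Sylvester--Gallai configuration. So we may assume that $P$ spans $\PP^{r-1}$, and then it is semistable by Lemma \ref{sgss}. Since $k\le k(k-1)/2$ for $k\ge3$, the identity (\ref{pairs}) gives
\begin{equation}\label{upper}
\sum_kk\,t_k\le\frac{n(n-1)}2 .
\end{equation}

(a) Take $\mu=\lceil\sqrt{4n/3}\,\rceil$. As $n\ge4$, we have $\mu<\sqrt{4n/3}+1<2\sqrt n$, so $\mu n<2n^{3/2}\le2p$. Corollary \ref{constant} gives
\[
\sum_kk\,t_k\ge\frac{n^2}2+n-\frac{2(n-4)^2}{\mu^2}>\frac{n^2}2+n-\frac{3n}2,
\]
contradicting (\ref{upper}).

(b) Take $\mu=5$. Corollary \ref{constant} gives
\[
\sum_kk\,t_k\ge\frac35n^2+n-\frac{12}{125}(n-5)^2>\frac{63}{125}n^2,
\]
again contradicting (\ref{upper}).
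\end{proof}

\section{Final remarks and further questions}

We close with two problems that our results leave open.

(i) Theorem \ref{langerp} gives the constant $1/3$ for $n=o(p)$, but the exact inequality only for $n\le\sqrt p$. Larger weights would reduce the error term, but Remark \ref{frob} shows that Lemma \ref{key} then fails because of the Frobenius derivation. Example \ref{fail} suggests the following.

\begin{question}\label{linear}
Does (\ref{lan}) hold for every set of $n\le3p$ points in characteristic $p$ with at most $2n/3$ of them on any line? Does it hold at least for $n\le cp$, with an absolute constant $c>0$?
\end{question}

(ii) In Theorem \ref{kelly}, dimension four is excluded with a margin of order $n^2$, and dimension three with a margin of order $n$. This accounts for the two different ranges. It would be interesting to know whether a Sylvester--Gallai configuration spanning $\PP^3$ must have at least $cp$ points.

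\end{document}
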